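# The Number of Moduli of Abelian Varieties with a Very Singular Theta Divisor

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper asks how many moduli a principally polarized abelian variety $(X,\Theta)$ of dimension $g$ can have if ${\rm Sing}(\Theta)$ has codimension at most $c$ in $X$. Jacobians have $c=4$ and $3g-3$ moduli, and Prym varieties have $c=6$ and $3g$ moduli. Non-simple abelian varieties form much larger families, so we consider families whose very general member has endomorphism ring $\mathbb Z$. For these, Ciliberto and van der Geer [C-G1], [C-G2] conjectured an upper bound of about $(c-1)g$.

We show that the dependence on $c$ is at most logarithmic: the number of moduli is at most
$$
(1+\lfloor \log_2 c\rfloor)\,g+c(c+5)/2 .
$$
For $4\le c\le 7$ the coefficient of $g$ is $3$, which is optimal. For $c=6$ the bound improves to $3g+6$. So no such family exceeds the Prym locus in dimension by more than six, whereas the conjecture would allow $5g-10$ moduli.

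The proof lowers $g$ one step at a time by degenerations of torus rank one. In each step we follow the locus of points $a$ for which $\Theta$ and $\Theta-a$ are tangent along a large subvariety. A step can lose more than three moduli only if this locus grows, and its growth is bounded until the codimension of ${\rm Sing}(\Theta)$ has been halved.

## 1. Review of Known Results

We work over $\mathbb C$. Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. The Andreotti–Mayer loci are the closed subsets
$$
N_{g,k}=\{(X,\Theta)\in\mathcal A_g:\ \dim{\rm Sing}(\Theta)\ge k\}.
$$
We say that an irreducible closed subvariety of $\mathcal A_g$ has *no extra endomorphisms* if its very general member has endomorphism ring $\mathbb Z$. That member is then simple.

**(1.1) Theorem.** (Andreotti–Mayer [A-M], Debarre [D2]) *For $g\ge4$ the Jacobian locus is a component of $N_{g,g-4}$. For $g\ge 6$ the Prym locus lies in $N_{g,g-6}$, and for $g\ge7$ it is a component.*

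Neither locus has extra endomorphisms. On the other hand, Debarre [D1] found components of $N_{g,g-4}$ of codimension $g'(g-g')$, $2\le g'\le g/2$, which consist of non-simple abelian varieties. In codimension at most three there is now a classification; see also Meng–Popa [Me-P].

**(1.2) Theorem.** (Ein–Lazarsfeld [E-L], Huang–Jiang [H-J]) *An indecomposable member of $N_{g,g-3}$ is a hyperelliptic Jacobian.*

For $g\ge4$ and $1\le k\le g-3$, Ciliberto and van der Geer [C-G1] proved that $N_{g,k}$ has codimension at least $k+2$, and at least $k+3$ if $g\ge5$ and $k>g/3$. We quote their conjecture in the form given in [C-G2], where it is proved for $k=1$.

**(1.3) Conjecture.** *For $1\le k\le g-3$, a component of $N_{g,k}$ with no extra endomorphisms has codimension at least $\binom{k+2}{2}$, with equality only for the Jacobian and hyperelliptic loci.*

With $c=g-k$, the conjectured upper bound for the dimension is $\binom{c+1}{2}+k(c-1)-1$.

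## 2. Bounds on the Number of Moduli

Let $\mu(g,c)$ be the largest dimension of an irreducible subvariety of $N_{g,g-c}$ with no extra endomorphisms.

**(2.1) Theorem.** *Let $4\le c\le g$ and $\ell=\lfloor\log_2c\rfloor$. Then*
$$
\mu(g,c)\le(\ell+1)\,g+\frac{c(c+5)}2 .
$$
*In particular, $\mu(g,c)=3g+O(1)$ for $4\le c\le7$.*

**(2.2) Theorem.** *For $g\ge6$ we have $3g\le\mu(g,6)\le3g+6$.*

The lower bounds come from (1.1). Nothing is assumed about the multiplicity or the type of the singularities. Since $\binom{g+1}2-\binom{c+1}2=kg-\binom k2$, Theorem (2.1) gives the following bound on the codimension.

**(2.3) Corollary.** *For $k\le g-4$, a component of $N_{g,k}$ with no extra endomorphisms has codimension at least*
$$
kg-\binom k2-g(\log_2g+3).
$$

The bound (2.1) is strictly better than the conjectured one when $k(c-\ell-2)>(\ell+3)c+1$. This holds whenever $c\ge5$ and $k>5\ell+16$. If $k/\log g\to\infty$ and $k/g\to0$, we get codimension at least $(1-o(1))kg$, where the conjecture asks for about $k^2/2$.

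## 3. Chern Classes and Degenerations of Rank One

In this section we show that a large family always has a degeneration of torus rank one whose abelian part again has no extra endomorphisms. The use of the Ax–Schanuel theorem to force degenerations is due to Grushevsky, Mondello, Salvati Manni and Tsimerman [GMST]. Chern forms of the Hodge bundle were used to study subvarieties of $\mathcal A_g$ by Keel and Sadun [K-S].

A subvariety is *Hodge generic* if its very general member has Mumford–Tate group ${\rm GSp}_{2g}$.

**(3.1) Lemma.** *If $M\subset\mathcal A_g$ has no extra endomorphisms and $\dim M>g$, then $M$ is Hodge generic.*

*Proof.* We use the classification of Mumford–Tate groups of abelian varieties with endomorphism ring $\mathbb Z$, see [P, §4]. Over $\mathbb C$ the derived group is isogenous to a product of an odd number $s$ of isomorphic simple factors. The space $H^1$ is the tensor product of symplectic representations of these factors, and the Hodge cocharacter is non-trivial in only one of them. The possibilities for a factor are:

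- ${\rm SL}_{2a}$ acting on $\wedge^a\mathbb C^{2a}$, with $a\ge3$;
- ${\rm Spin}_n$ in a spin or half-spin representation, with $n\ge11$;
- ${\rm Sp}_{2a}$ in its standard representation.

The associated symmetric domain has dimension $2a-1$, $n-2$ and $a(a+1)/2$ respectively, and this bounds $\dim M$. It is at most $g$ except in the third case with $s=1$. $\square$

We view the Siegel space $\mathbb H_g$ as an open subset of the Grassmannian $\check{\mathbb H}$ of Lagrangian subspaces $F\subset\mathbb C^{2g}$. The Hodge bundle is the restriction of the tautological bundle $\mathcal F$. Let $\lambda_i$ be its Chern classes and $\omega_i$ its Chern forms for the Hodge metric.

Let $I_j$ be the variety of $j$-dimensional isotropic subspaces $U\subset\mathbb C^{2g}$. For a submanifold $N\subset\check{\mathbb H}$ consider the projection
$$
p_{N,j}:\ \{(F,U)\in N\times I_j:\ U\subset F\}\longrightarrow I_j .
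$$

**(3.2) Lemma.** *Let $N\subset\mathbb H_g$ be a complex submanifold. The form $\omega_g\omega_{g-1}\cdots\omega_{g-j+1}$ is semipositive on $N$. Its restriction to $N$ is non-zero at $F$ if and only if $p_{N,j}$ is a submersion at some point $(F,U)$.*

*Proof.* Take the volume form of mass one on $I_j$ that is invariant under the compact symplectic group. Pull it back by $p_{\check{\mathbb H},j}$ and integrate over the fibres of the projection to $\check{\mathbb H}$. The resulting invariant form $\Omega$ has both stated properties. It represents the class of
$$
\check{\mathbb H}_U=\{F:\ F\supset U\}.
$$

A vector $u\neq0$ defines a section $\langle u,\cdot\rangle$ of $\mathcal F^\vee$, which vanishes transversally along $\{F\ni u\}$. This is the Lagrangian Grassmannian of $u^\perp/u$, and on it $\mathcal F$ has the same Chern classes as $\mathcal F/u$. By induction $[\check{\mathbb H}_U]=c_g(\mathcal F^\vee)\cdots c_{g-j+1}(\mathcal F^\vee)$.

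An invariant form on a compact symmetric space is determined by its class. So $\Omega$ is the corresponding product of the invariant Chern forms of $\mathcal F^\vee$. At the base point of $\mathbb H_g$ these agree with the $\omega_i$, because the curvature changes sign on passing to the compact dual. The lemma therefore holds at the base point, and everywhere by ${\rm Sp}_{2g}(\mathbb R)$-invariance. $\square$

**(3.3) Lemma.** *If $g\ge3$ and $M\subset \mathcal A_g$ is Hodge generic of dimension $m\ge3g-3$, then $\omega_g\omega_{g-1}\omega_{g-2}$ does not vanish identically on $M$.*

*Proof.* Let $N\subset\mathbb H_g$ be a lift of a small ball in the smooth locus of $M$. The subvariety $\check{\mathbb H}_U$ has codimension $3g-3$ for $U\in I_3$. Suppose $p_{N,3}$ is nowhere a submersion. Then each of its fibres $N\cap\check{\mathbb H}_U$ has dimension greater than $m-(3g-3)\ge0$ at each of its points.

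By the Ax–Schanuel theorem [MPT, Thm. 1.1], a component of excess dimension of the intersection of $N$ with an algebraic subvariety of $\check{\mathbb H}$ maps into a proper weakly special subvariety of $\mathcal A_g$. Choose a fibre through a Hodge generic point. Since ${\rm Sp}_{2g}$ is simple, the only proper weakly special subvariety through that point is the point itself. This is a contradiction. $\square$

We say that a sequence $X_\nu\in\mathcal A_g$ *tends to* $(B,b)$ if the $X_\nu$ have period matrices
$$
\begin{pmatrix}\tau_\nu&b_\nu\\ b_\nu^t&\sigma_\nu\end{pmatrix}
\quad\text{with}\quad \tau_\nu\to\tau\in\mathbb H_{g-1},\quad b_\nu\to b\in\mathbb C^{g-1},\quad {\rm Im}\,\sigma_\nu\to\infty .
$$
Here $(B,\Xi)$ is the principally polarized abelian variety with period matrix $\tau$, and we also write $b$ for the image of $b$ in $B$. The pairs $(B,b)$ are the boundary points of torus rank one, see [M2].

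**(3.4) Theorem.** *Let $g\ge4$, and let $M\subset\mathcal A_g$ have no extra endomorphisms and dimension at least $3g-3$. Then there are a subvariety $M'\subset\mathcal A_{g-1}$ with no extra endomorphisms and an integer $f\geq 0$ with*
$$
\dim M=\dim M'+f+1,
$$
*such that for general $B\in M'$ there is an $f$-dimensional variety of points $b\in B$ for which $(B,b)$ is a limit of members of $M$.*

*Proof.* We need two known facts.

1. The class $\lambda_g$ vanishes in the rational Chow ring of $\mathcal A_g$ ([G]).
2. Consider a semi-abelian scheme over a smooth projective variety which is a polarized abelian scheme outside a normal crossing divisor. Then any polynomial in the $\omega_i$ is integrable, and as a current it represents the same polynomial in the $\lambda_i$ ([M1], [Ko, §5]).

Pass to level three, and let $\overline M$ be the closure of a component over $M$ in a smooth projective toroidal compactification. Put $m=\dim M$. The form $\omega_1$ is Kähler, so (3.1)–(3.3) and fact 2 give
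$$
\deg\big(\lambda_g\lambda_{g-1}\lambda_{g-2}\lambda_1^{m-3g+3}\cap[\overline M]\big)>0 .
$$
By fact 1, $\lambda_g\cap[\overline M]$ is a sum of rational cycles supported on the boundary divisors of $\overline M$. Hence there is a boundary divisor $D$ of $\overline M$ such that $\lambda_{g-1}\lambda_{g-2}\ne0$ in $H^*(\tilde D,\mathbb Q)$ for every smooth projective alteration $\tilde D\to D$.

Let $r\ge1$ be the generic torus rank along $D$. For suitable $\tilde D$, the semi-abelian scheme on $\tilde D$ is an extension by $\mathbb G_m^r$ of a semi-abelian scheme $G'$ of relative dimension $g-r$ to which fact 2 applies ([F-C, I.2.9]). The two have the same classes $\lambda_i$. Since $\lambda_{g-1}\neq0$, we get $r=1$.

Let $M'$ be the closure of the image of $D$ in $\mathcal A_{g-1}$, and let $f$ be the dimension of the general fibre of $D\dashrightarrow M'$. It remains to see that $M'$ has no extra endomorphisms.

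By fact 2 for $G'$, the form $\omega_{g-1}\omega_{g-2}$ is not identically zero on $M'$. By (3.2) there is a lift $N\subset\mathbb H_{g-1}$ of a ball in $M'$ such that the image of $p_{N,2}$ contains an open set. An endomorphism $e$ of a very general member of $N$ preserves every $F\in N$. So $\langle eu,u'\rangle=0$ for all $u,u'\in U$, for $U$ in an open subset of $I_2$, and hence for all $U\in I_2$. Thus $eu\in(u^\perp)^\perp=\mathbb Cu$ for every $u$, and $e$ is a scalar. $\square$

## 4. A Result on Intersections of Translates

Debarre and Moonen [D-M] proved that the addition map of two subvarieties of a simple abelian variety is semismall if their dimensions add up to at most that of the ambient variety. We need a version without this restriction. Like theirs, our proof rests on the convolution of perverse sheaves.

**(4.1) Proposition.** *Let $B$ be a simple abelian variety of dimension $h$ and $S\subset B$ a closed subset of dimension $s$. Let $d\ge0$ be an integer with $d>2s-h$. Then*
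$$
\dim\{b\in B:\ \dim S\cap(S+b)\ge d\}\le2(s-d).
$$

*Proof.* We may assume $2(s-d)<h$. We use the following results of Krämer and Weissauer [K-W, Thms. 1.1, 1.2 and Prop. 10.1]. Given a perverse sheaf $P$, a general local system $L$ of rank one satisfies $H^i(B,P\otimes L)=0$ for $i\ne0$. It also satisfies $H^i(S,L)=0$ for $i>s$. Finally, since $B$ is simple, a perverse sheaf of Euler characteristic zero is a shifted local system.

Let $\delta:S\times S\to B$ be the difference map and $K=R\delta_*\mathbb C[2s]$. For general $L$ and $i>0$ the Künneth formula gives
$$
H^0(B,{}^pH^i(K)\otimes L)=H^i(B,K\otimes L)=H^{i+2s}(S\times S,L\boxtimes L^{-1})=0 .
$$
So ${}^p\tau_{>0}K$ has locally constant cohomology sheaves.

Put $j=2d-2s$. The sheaves $\mathcal H^j$ and $\mathcal H^{j+1}$ of ${}^p\tau_{\le0}K$ are supported on a closed set $E$ of dimension at most $2(s-d)$. Hence $\mathcal H^j(K)$ is locally constant on $B\setminus E$. Its stalk at $b$ is $H^{2d}(S\cap(S+b),\mathbb C)$, which is non-zero exactly when $\dim S\cap(S+b)\ge d$. For general $b$ the stalk is zero, because $d>2s-h$. So it is zero on all of $B\setminus E$. $\square$

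## 5. Tangencies of Theta and Its Translates

Write $\mathbf e(x)=e^{2\pi ix}$. Let $(B,\Xi)$ have dimension $h$, period matrix $\tau$ and Riemann theta function $\theta$. For $a\in\mathbb C^h$ put
$$
G_a=(\mathbb C^h\times\mathbb C^*)\big/\big\langle (e_i,1),\ (\tau e_i,\mathbf e(a_i)):\ 1\le i\le h\big\rangle ,
$$
where $e_1,\dots,e_h$ is the standard basis. This is the extension of $B$ by $\mathbb G_m$ defined by $a$. The equation
$$
\theta(z)+w\,\theta(z+a)=0
$$
defines an algebraic divisor in $G_a$. Its singular locus $\Sigma(B,a)$ is given by
$$
\theta(z)=\theta(z+a)=0,\qquad\nabla\theta(z)+w\,\nabla\theta(z+a)=0. \tag{1}
$$
We define the constructible set
$$
Y_c(B)=\{a\in B:\ \dim\Sigma(B,a)\ge h+1-c\}.
$$
It contains $0$ for $c\geq 2$. Apart from the contribution of ${\rm Sing}(\Xi)$, these are the tangency loci of Mumford [M2] and Ciliberto–van der Geer [C-G2]. The first half of the next proof is their Gauss map argument.

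**(5.1) Proposition.** *Let $B$ be simple of dimension $h\ge c\ge4$, and suppose that ${\rm Sing}(\Xi)$ has codimension greater than $c/2$ in $B$. Then $\dim Y_c(B)\le c-1$. If $c$ is even, then $\dim Y_c(B)\le c-2$.*

*Proof.* In (1) the points $z$ and $z+a$ are either both smooth or both singular on $\Xi$.

In the first case $w$ is determined by $z$, and the two points have the same image under the Gauss map. The Gauss map has finite fibres on the smooth locus of $\Xi$, since a curve in a fibre would lie in a translate of a proper abelian subvariety. So the pairs of smooth points with the same image form a set of dimension at most $h-1$. The difference map on this set has fibres of dimension $\ge h+1-c$ only over a set of dimension at most $c-2$.

In the second case $w$ is arbitrary. With $S={\rm Sing}(\Xi)$ of codimension $c'$, the condition becomes $\dim S\cap(S-a)\ge h-c$. Since $2c'>c$, Proposition (4.1) applies. It bounds the dimension of the set of such $a$ by $2(c-c')$, which is even and less than $c$. $\square$

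## 6. The Tangency Loci at the Boundary

We now compare $Y_c(X_\nu)$ with $Y_c(B)$ when $X_\nu$ tends to $(B,b)$. Put $h=g-1$. Let $X$ have period matrix $\left(\begin{smallmatrix}\tau&b\\ b^t&\sigma\end{smallmatrix}\right)$, and write $q=\mathbf e(\sigma)$ and $q^s=\mathbf e(s\sigma)$. Then $X$ is the quotient of $\mathbb C^h\times\mathbb C^*$ by the group generated by
$$
(e_i,1),\qquad(\tau e_i,\mathbf e(b_i)),\qquad(b,q).
$$
A translate of $\Theta$ is the zero set of
$$
F(z,t)=\sum_{n\in\mathbb Z}q^{n(n-1)/2}\,t^n\,\theta(\tau,z+nb).
$$
For a point $a=(\alpha,u)$ of $X$, the group $G_a$ is the quotient of $\mathbb C^h\times\mathbb C^*\times\mathbb C^*$ by the group generated by
$$
(e_i,1,1),\qquad(\tau e_i,\mathbf e(b_i),\mathbf e(\alpha_i)),\qquad(b,q,u).
$$
The locus $\Sigma(X,a)$ is the singular locus of $F(z,t)+wF(z+\alpha,ut)=0$.

The functions
$$
\rho_1=\log|t|+2\pi\,({\rm Im}\,b)^t({\rm Im}\,\tau)^{-1}{\rm Im}\,z,\qquad
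\rho_2=\log|w|+2\pi\,({\rm Im}\,\alpha)^t({\rm Im}\,\tau)^{-1}{\rm Im}\,z
$$
are homomorphisms to $\mathbb R$ which vanish on the first $2h$ generators, and $\rho_1$ does not vanish on the last one. The next lemma lets us prescribe the sizes of $t$ and $w$ on a subvariety.

**(6.1) Lemma.** *Let $X$ be simple.*

*i) On the preimage of a closed subvariety $Z\subset X$ of positive dimension, $\rho_1$ takes every real value.*

*ii) Let $a$ be non-torsion. On the preimage of a closed algebraic subvariety $Z\subset G_a$ of dimension $n\ge2$, the pair $(\rho_1,\rho_2)$ takes every value in $\mathbb R^2$.*

*Proof.* We may take $Z$ irreducible.

i) The function $\rho_1$ induces a map from $X$ to a circle. If $Z$ does not map onto the circle, this map lifts to a real pluriharmonic function on the compact variety $Z$, and so it is constant. Then the non-zero invariant holomorphic form $\partial\rho_1$ vanishes on $Z$. This is impossible, as $X$ is simple.

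ii) We first show that $\partial\rho_1\wedge\partial\rho_2$ does not vanish identically on $Z$. If it did, a coset of the analytic subgroup of codimension two defined by $\partial\rho_1=\partial\rho_2=0$ would meet $Z$ in a germ of dimension at least $n-1$. By Ax's theorem [Ax], such an intersection of excess dimension lies in a coset of a proper connected algebraic subgroup of $G_a$. Since $X$ is simple and $a$ is not torsion, the only one of positive dimension is $\mathbb G_m$. But $\partial\rho_2$ does not vanish on $\mathbb G_m$.

The pair $\rho=(\rho_1,\rho_2)$ induces a proper map from $G_a$ to a cylinder $Q=\mathbb R^2/\mathbb Zv$, where $v=\rho(b,q,u)$. Let $\kappa$ be an invariant Kähler form on $G_a$. For a compactly supported $2$-form $\eta$ on $Q$ put
$$
J(\eta)=\int_Z\rho^*\eta\wedge d^c\rho_1\wedge d^c\rho_2\wedge\kappa^{n-2}.
$$
Invariant forms on $G_a$ are closed, so by Stokes' theorem $J(\eta)$ depends only on $\int_Q\eta$. For $\eta=\chi\,d\rho_1\wedge d\rho_2$ the integrand is a non-zero constant multiple of
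$$
(\chi\circ\rho)\; i\partial\rho_1\wedge\bar\partial\rho_1\wedge i\partial\rho_2\wedge\bar\partial\rho_2\wedge\kappa^{n-2}.
$$
Hence $J(\eta)\ne0$ for some $\chi\ge0$, and therefore for every $\eta$ with non-zero integral. So $\rho(Z)$ is dense in $Q$. It is also closed. $\square$

**(6.2) Lemma.** *Let $S_\nu$ and $S$ be closed analytic subsets of a complex manifold, and suppose that every limit point of the sequence $S_\nu$ lies in $S$. If $x_\nu\in S_\nu$ tends to $x$ and $\dim_{x_\nu}S_\nu\ge d$, then $\dim_xS\ge d$.*

*Proof.* Otherwise, in local coordinates, some linear space $L$ of codimension $d-1$ meets $S$ in the isolated point $x$. The parallel space through $x_\nu$ meets $S_\nu$ in a set of positive dimension, which must reach any fixed small sphere around $x$. In the limit we get a point of $S\cap L$ on that sphere, a contradiction. $\square$

Part ii) of the following proposition is the main step of the proof. Part i) is in the spirit of the boundary analysis in [M2] and [C-G2].

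**(6.3) Proposition.** *Let $g>c$, and let $X_\nu\in \mathcal A_g$ be simple and tend to $(B,b)$.*

*i) If all $X_\nu$ lie in $N_{g,g-c}$, then $b\in Y_c(B)$ and $B\in N_{g-1,g-1-c}$.*

*ii) If $\dim Y_c(X_\nu)\ge\phi\ge1$ for all $\nu$, then*
$$
\dim\big(Y_c(B)\cap(Y_c(B)+b)\big)\ge\phi-1 .
$$

*Proof.* Let $\theta$ be the theta function of $B$. Locally uniformly on $\mathbb C^h\times\mathbb C^*$ we have
$$
\begin{aligned}
F_\nu(z,t)&\to\theta(z)+t\,\theta(z+b),\\
F_\nu(z,q_\nu^st)&\to\theta(z)&&(0<s<1),\\
q_\nu^{-s}F_\nu(z,q_\nu^st)&\to t\,\theta(z+b)&&(-1<s<0).
\end{aligned}\tag{2}
$$
The points given by (6.1) can be moved by the first $2h$ generators so that $z$ stays bounded. Then $\rho_1-\log|t|$ stays bounded, and so does $\rho_2-\log|w|$ as long as $\alpha$ does. Consequently, after any rescaling of $t$ and $w$ by powers of $q_\nu$, the preimages of the subvarieties in (6.1) meet a compact set independent of $\nu$.

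i) Apply this remark to a component of ${\rm Sing}(\Theta_\nu)$ of dimension at least $g-c\ge1$, and use (6.2). It follows that the hypersurfaces defined by the first two limits in (2) have singular loci of dimension at least $g-c$. The first gives $b\in Y_c(B)$. The second does not involve $t$, so it gives $\dim{\rm Sing}(\Xi)\ge g-c-1$.

ii) Let $W_\nu\subset X_\nu$ be the closure of an irreducible locally closed subset of $Y_c(X_\nu)$ of dimension at least $\phi$. Put
$$
S_\nu=\{(\alpha,u)\in\mathbb C^h\times\mathbb C^*:\ (\alpha,q_\nu^{1/2}u)\ \text{maps into}\ W_\nu\}.
$$
By the remark above, the $S_\nu$ meet a fixed compact set. We claim that every limit point $(\alpha,u)$ of the $S_\nu$ satisfies
$$
\alpha\in Y_c(B)\quad\text{and}\quad\alpha-b\in Y_c(B). \tag{3}
$$
Granting this, let $E\subset \mathbb C^h$ be the preimage of the closure of $Y_c(B)\cap(Y_c(B)+b)$. Then (6.2) gives $\dim(E\times\mathbb C^*)\ge\phi$, which is the assertion.

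To prove (3), note that the non-torsion points of $Y_c(X_\nu)$ are dense in $W_\nu$. So along a subsequence, $(\alpha,u)$ is the limit of points $(\alpha_\nu,u_\nu)$ such that $a_\nu=(\alpha_\nu,q_\nu^{1/2}u_\nu)$ is a non-torsion point of $Y_c(X_\nu)$. Then $\Sigma(X_\nu,a_\nu)$ has a component of dimension at least $g+1-c\ge2$. Its preimage lies in the singular locus of the hypersurface defined by
$$
\Phi_\nu(z,t,w)=F_\nu(z,t)+wF_\nu(z+\alpha_\nu,q_\nu^{1/2}u_\nu t).
$$
We rescale in two different ways. By (2),
$$
\begin{aligned}
\Phi_\nu(z,q_\nu^{1/4}t,w)&\to\theta(z)+w\,\theta(z+\alpha),\\
q_\nu^{1/4}\,\Phi_\nu(z,q_\nu^{-1/4}t,q_\nu^{-1/4}w)&\to t\,\theta(z+b)+w\,\theta(z+\alpha).
\end{aligned}
$$
By (6.1) ii) and (6.2), both limit hypersurfaces have singular loci of dimension at least $g+1-c$. The first equation is independent of $t$, and the second involves only $z$ and $w/t$. So $\Sigma(B,\alpha)$ and $\Sigma(B,\alpha-b)$ have dimension at least $g-c=h+1-c$. This proves (3). $\square$

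**(6.4) Example.** For the Jacobian of a curve $C$, the locus $Y_4$ contains the surface $C-C$. When a curve acquires a node, the limit is $({\rm Jac}(C),p-p')$, where $C$ is the normalization and $p,p'$ lie over the node. The surface $C-C$ meets its translate by $p-p'$ in a set containing the curve $p-C$, in accordance with (6.3). Proposition (4.1) shows that such translates depend on at most two parameters. With the smoothing parameter, these are the three moduli per unit of genus.

## 7. Proof of the Theorems

We prove (2.1) by induction on $c$. Let $M\subset N_{g,g-c}$ have no extra endomorphisms, and put $c'=\lfloor c/2\rfloor$.

We construct subvarieties $M_i\subset N_{i,i-c}$ with no extra endomorphisms, starting from $M_g=M$. If $i>c$ and $\dim M_i\ge3i-3$, Theorem (3.4) gives a subvariety $M'$ and an integer $f_i$. Very general members are dense in $M_i$, so (6.3) applies to every limit $(B,b)$ of members of $M_i$. In particular $M'\subset N_{i-1,i-1-c}$. If $M'$ is not contained in $N_{i-1,i-1-c'}$, we put $M_{i-1}=M'$ and continue. The process ends at some $M_h$, for one of three reasons:

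- (A) $h=c$;
- (B) $\dim M_h<3h-3$;
- (C) the subvariety $M'$ obtained from $M_h$ lies in $N_{h-1,h-1-c'}$.

Let $\phi_i$ be the dimension of $Y_c(X)$ for general $X\in M_i$, and let $\epsilon_i=i-\phi_i$ be its codimension. For $h<i\le g$, Propositions (5.1) and (6.3) give
$$
f_i\le\phi_{i-1}\le c-1,\qquad 1\le \epsilon_{i-1}\le \epsilon_i . \tag{4}
$$

Call the index $i$ *bad* if $\phi_i\ge2$ and $2\epsilon_{i-1}\le \epsilon_i$. Put $\psi_i=\max(\phi_i,2)$. We claim that if $i$ is not bad, then
$$
f_i\le2+2(\psi_{i-1}-\psi_i). \tag{5}
$$
For $\phi_i<2$ this follows from $f_i\le\phi_{i-1}$. For $\phi_i\ge2$, take $B\in M_{i-1}$ very general and let $S$ be the closure of $Y_c(B)$. By (6.3) ii) we have $\dim S\cap(S+b)\ge\phi_i-1$ for $b$ in a variety of dimension $f_i$. The inequality $2\epsilon_{i-1}>\epsilon_i$ says that $\phi_i-1>2\phi_{i-1}-(i-1)$. So (4.1) applies and yields $f_i\le2(\phi_{i-1}-\phi_i+1)$, which proves (5).

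If $i$ is bad, then
$$
\phi_{i-1}-\phi_i=\epsilon_i-\epsilon_{i-1}-1\ge \epsilon_{i-1}-1\ge0. \tag{6}
$$
By (4), inequality (5) then fails by at most $c-3$. Also (4) and (6) give $1\le \epsilon_{i-1}\le c-2$. This number is at least halved from one bad index to the next lower one, so there are at most $\ell+1$ bad indices.

If $h<g$ we have $\psi_h-\psi_g\le c-3$. Summing $\dim M_i-\dim M_{i-1}=f_i+1$, we obtain in all cases
$$
\dim M\le\dim M_h+3(g-h)+(\ell+3)(c-3). \tag{7}
$$

In cases (A) and (B) we have
$$
\dim M_h\le3h+c(c-5)/2. \tag{8}
$$
In case (C) we have $\dim M_h\le\dim M'+h$, since $f_h\le h-1$. If $c'\le3$, then $\dim M'\le2h-3$ by (1.2). So $\dim M_h\le3h-3$, and (8) holds again. From (7), (8) and $c\le g$ we get
$$
\dim M\le3g+\ell c+\binom{c+1}2\le(\ell+1)g+2c+\binom{c+1}2,
$$
which is the required bound.

There remains case (C) with $c'\ge4$. Then $\lfloor\log_2c'\rfloor=\ell-1$, and by induction
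$$
\dim M_h\le(\ell+1)h+c'(c'+5)/2 .
$$
Since $c\ge8$, we have $\ell\le c/4+1$, and so
$$
(\ell+3)(c-3)\le\Big(\frac c4+4\Big)(c-3)\le\frac{3c^2}8+\frac{5c}4\le\frac{c(c+5)}2-\frac{c'(c'+5)}2 .
$$
Together with (7) this proves Theorem (2.1). $\square$

For Theorem (2.2) we take $c=6$ in the same construction. Now (5.1) gives $f_i\le\phi_{i-1}\le4$ and $\epsilon_{i-1}\ge2$. At a bad index, (6) shows that $\psi_{i-1}-\psi_i\ge1$, so (5) holds for every index. Hence
$$
\dim M\le\dim M_h+3(g-h)+4 .
$$
In case (A), $M_6$ lies in the divisor $N_{6,0}$, so $\dim M_h\le20=3h+2$. In cases (B) and (C) we saw that $\dim M_h\le3h-3$. Therefore $\dim M\le3g+6$. $\square$

## 8. The Logarithm

We do not know whether the logarithm in (2.1) is needed for $c\ge8$. It enters only through case (C). There ${\rm Sing}(\Xi)$ meets every translate of itself in codimension at most $c$, so $Y_c(B)=B$ and our argument puts no condition on $b$. A bound for $f_h$ in this case depending only on $c$ would, by the same induction, answer the first question below.

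**(8.1) Problem.** *Is $\mu(g,c)-3g$ bounded for each fixed $c\geq 4$? For large $g$, is the Prym locus the only subvariety of $N_{g,g-6}$ of dimension at least $3g$ with no extra endomorphisms?*
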